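\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\Cr}{\mathscr C}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\rK}{\mathrm K}
\newcommand{\rL}{\mathrm L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
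\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title[The Lenard--Balescu limit on Anosov manifolds]{Beyond chaotic Vlasov equations: the Lenard--Balescu limit on Anosov manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hamiltonian dynamics of $N$ particles with a smooth mean-field interaction on a closed Anosov manifold. The coupling is small but independent of $N$, and only the initial data are random. When the interaction is cut off at very small and very large speeds, we prove that the empirical measure follows the Vlasov equation for $t\ll N$ and the nonlinear Lenard--Balescu equation, with its dynamical screening, on the kinetic time scale $t\sim N$. It then relaxes to a Maxwellian. Without cutoff, we justify the Vlasov equation, and the Lenard--Balescu correction for homogeneous data, up to time $N^{1-\eps}$. The proof rests on an integration by parts along the unstable directions of the $N$-body flow, which is uniform in $N$ and in time.
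\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\Sigma,\mathrm g)$ be a smooth, closed and connected Riemannian manifold of dimension $n\geqslant2$ whose geodesic flow on $M_1=\mathrm S^*\Sigma$ is Anosov. Any metric of negative sectional curvature is an example. For $z=(x,\xi)\in\mathrm T^*\Sigma$ we write $r=|\xi|_x$ and $\mathrm H=r^2/2$. The volume $\dd x$ of $\Sigma$ and the Liouville measure $\rL_1$ of $M_1$ are normalized to have mass one, and $\dd\rL=r^{n-1}\dd r\,\dd\rL_1$. We fix a real symmetric kernel $K\in\Cr^\infty(\Sigma\times\Sigma)$ with $\int K(x,y)\dd y=0$, and denote by $\rK$ the associated operator. We consider $N$ particles $Z(t)=(z_1(t),\dots,z_N(t))$ governed by the Hamiltonian
\begin{equation}\label{eq:HN}
\mathrm H_N=\sum_{i}\mathrm H(z_i)+\frac1{2N}\sum_{i,j}k(z_i,z_j),\qquad k(z,z')=\kappa\,q(r)q(r')K(x,x').
\end{equation}
The constant $\kappa\in\R$ does not depend on $N$. The function $q$ is either equal to $1$, which gives Newton's equations, or a smooth real cutoff.

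The points $z_i(0)$ are independent with a common probability density $u_0$. We call $u_0$ \emph{admissible} if $u_0=h_0(r)e^{\phi_0(z)}$, with $\phi_0$ smooth and $h_0\geqslant0$ bounded and compactly supported in $(0,\infty)$. We call it \emph{homogeneous} if moreover $\phi_0=0$. Neither needs to be close to a Maxwellian.

As $N\to\infty$, the empirical measure $\mu_t=\frac1N\sum_i\delta_{z_i(t)}$ converges to the solution of the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_tu+\{\mathrm H+\Phi[u],u\}=0,\qquad \Phi[u](z)=\int k(z,z')u(z')\,\dd\rL(z'),\qquad u|_{t=0}=u_0 .
\end{equation}
For $q\equiv1$, Chaubet, Han-Kwan and Rivi\`ere \cite{CHR} proved that small solutions of \eqref{eq:vlasov} supported away from the null section converge weakly and exponentially fast to a function of $r$. Every function of $r$ is a steady state of \eqref{eq:vlasov}, but the particles are not expected to stay in such a state. Kinetic theory predicts that their correlations, of size $1/N$, drive them to thermal equilibrium over times of order $N$, according to the Lenard--Balescu equation \cite{Bal,Len}. The classical estimate of Dobrushin \cite{Dob} describes \eqref{eq:HN} only for $t\lesssim\log N$.

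Let us write down the Lenard--Balescu equation of $(\Sigma,\mathrm g)$. For a function $\phi$ of zero mean on $\Sigma$, let $\mathsf M(t)\phi(x)$ be the average of $\phi$ over the endpoints of the geodesics of length $|t|$ issued from $x$. Set
$$
\partial_E=r^{-1}\partial_r,\qquad \dive_EF=r^{1-n}\partial_r(r^{n-2}F).
$$
We identify a density $f(r)$ with the measure $\nu=f\,r^{n-1}\dd r$, and a measure $\nu$ on the speeds with the measure $\nu\otimes\rL_1$ on phase space. Define
\begin{equation}\label{eq:defs}
\begin{aligned}
\mathsf C_r(t)&=q(r)^2\,\mathsf M(rt),&\qquad \Pi_r(\omega)&=\int_\R e^{-i\omega t}\mathsf C_r(t)\,\dd t,\\
\chi_\nu(t)&=\int\dive_E\partial_t\mathsf C_r(t)\,\nu(\dd r),& \widehat\chi_\nu(\omega)&=\int_0^\infty e^{-i\omega t}\chi_\nu(t)\,\dd t .
\end{aligned}
\end{equation}
The screened interaction is $D_\nu(\omega)=(1-\kappa\rK\widehat\chi_\nu(\omega))^{-1}\kappa\rK$, and the collision kernel is
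\begin{equation}\label{eq:B}
B_\nu(r,r_*)=\frac1{4\pi}\int_\R\omega^2\,\Tr\big[D_\nu(\omega)^*\,\Pi_{r_*}(\omega)\,D_\nu(\omega)\,\Pi_r(\omega)\big]\,\dd\omega .
\end{equation}
With $f_*=f(r_*)$, the equation reads
\begin{equation}\label{eq:LB}
\partial_\tau f=\mathcal Q(f):=\dive_E\int_0^\infty B_f(r,r_*)\big(f_*\,\partial_Ef-f\,\partial_{E_*}f_*\big)\,r_*^{n-1}\dd r_* .
\end{equation}
Solutions are weakly continuous curves of probability measures satisfying the weak form \eqref{eq:weak} below. Our main result is the following.

\begin{theo}\label{thm:main}
Let $0<r_0<1$ and $q\in\Cr_c^\infty((r_0,r_0^{-1}))$. There is $\kappa_0>0$ such that the following holds for $|\kappa|\leqslant\kappa_0$ and for every admissible $u_0$ supported in $\{r_0\leqslant r\leqslant r_0^{-1}\}$.

The solution $u(t)$ of \eqref{eq:vlasov} converges weakly to a bounded density $f_0(r)$, and \eqref{eq:LB} has a unique global solution $f$ with $f(0)=f_0$. There are $C,m,\gamma>0$ such that, for all $N\geqslant1$, $t\geqslant0$ and $\psi\in\Cr_c^\infty(\mathrm T^*\Sigma)$,
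\begin{equation}\label{eq:main}
\E\,\Big|\Big\la\mu_t-\big(u(t)-f_0+f(t/N)\big),\psi\Big\ra\Big|\leqslant C\,e^{Ct/N}N^{-\gamma}\|\psi\|_{\Cr^m}.
\end{equation}
If $u_0$ is homogeneous, then $u(t)=f_0=u_0$ and any $\gamma<1/2$ is allowed.
\end{theo}

Thus $\mu_t$ is close to $u(t)$ as long as $t\ll N$, and $\mu_{N\tau}$ converges to $f(\tau)$ for every $\tau>0$. The exponent $1/2$ cannot be exceeded, even at $t=0$. The weak convergence of $u(t)$ is a variant of the theorem of \cite{CHR}; the new statement is \eqref{eq:main}. It implies that the reversible system \eqref{eq:HN} thermalizes.

\begin{coro}\label{cor:thermal}
In Theorem~\ref{thm:main}, assume that $\kappa K\neq0$, that $J=\{q\neq0\}$ is an interval, and that $u_0$ is supported in $\{r\in\overline J\}$. Let $f_\infty$ be the probability density proportional to $e^{-\beta\mathrm H}\mathbf 1_J(r)$, $\beta\in\R$, with the same mean energy as $f_0$. There is $c>0$ such that, if $t_N/N\to\infty$ and $t_N\leqslant cN\log N$, then $\mu_{t_N}$ converges weakly to $f_\infty$ in probability.
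\end{coro}

The cutoff keeps the particles in a compact region away from the null section. We can dispense with it at all polynomial times below the kinetic scale.

\begin{theo}\label{thm:newton}
Let $q\equiv1$ and let $u_0$ be admissible. There is $\kappa_0>0$ such that the following holds for $|\kappa|\leqslant\kappa_0$ and every $\eps_0>0$.
\begin{enumerate}
\item There are $C,m,\gamma>0$ such that, for $0\leqslant t\leqslant N^{1-\eps_0}$ and $\psi\in\Cr_c^\infty(\mathrm T^*\Sigma)$,
$$\E|\la\mu_t-u(t),\psi\ra|\leqslant C(N^{-\gamma}+t/N)\|\psi\|_{\Cr^m}.$$
\item If $u_0$ is homogeneous and $N^{\eps_0}\leqslant t_N\leqslant N^{1-\eps_0}$, then for $\psi=\psi(r)\in\Cr_c^\infty((0,\infty))$,
$$\lim_{N\to\infty}\frac N{t_N}\,\E\la\mu_{t_N}-u_0,\psi\ra=\la\mathcal Q(u_0),\psi\ra .$$
\end{enumerate}
\end{theo}

\subsection{The Lenard--Balescu equation on the flat torus}
On the torus, with $q\equiv1$ and $K(x,y)=V(x-y)$, the operator $\Pi_r(\omega)$ acts on the Fourier mode $p$ as the average of $2\pi\delta(\omega-p\cdot v)$ over $|v|=r$. Then \eqref{eq:LB} is the usual Lenard--Balescu equation for radial densities, and $1-\kappa\rK\widehat\chi_\nu$ is the dielectric function.

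The derivation of that equation from Newton's laws is a long-standing problem. Duerinckx \cite{Due} obtained the nonlinear collision operator as a correction to the mean-field limit at times $t\ll\log N$. Duerinckx and Saint-Raymond \cite{DSR} obtained its linear version, for a tagged particle in a hot equilibrium bath, at times $N^\alpha$ with $\alpha<1/18$. The scale $t\sim N$ has been reached for linear equations in simplified models: by Duerinckx and Le Bihan \cite{DLB} for a toy model, and by Bodineau and Le Bris \cite{BLB} for a tagged particle in a free gas. Caglioti and Rousset \cite{CR} showed that particles stay near some stable Vlasov equilibria for polynomial times. We know of no earlier derivation of the nonlinear equation, on the kinetic time scale, from an autonomous Hamiltonian system with a fixed pair interaction and no noise.

\subsection{Coupled hyperbolic systems}
The closest earlier result is due to Dolgopyat and Liverani \cite{DL}. They couple a \emph{fixed} number of geodesic flows in negative curvature, let the coupling tend to zero, and obtain a diffusion for the energies. They use cutoffs of the form $q(r)q(r')$ as an intermediate step and remove them when $n\geqslant3$. In our regime the number of flows tends to infinity and the total coupling stays fixed. This is why screening survives in the limit.

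For maps, the mean-field equation of globally coupled Anosov diffeomorphisms is studied in \cite{BLS}. Estimates on unstable manifolds that are uniform in the number of units go back at least to \cite{KY}, and propagation of chaos for expanding maps is proved uniformly in time in \cite{ETT}. The individual units of these models have no conserved quantity, so they show no collisional evolution.

We borrow several ideas. Integration by parts along unstable directions is the basis of linear response theory \cite{Rue}, and we obtain concentration from it by Chatterjee's version of Stein's method \cite{Cha}. Our norms are simple relatives of the anisotropic norms of \cite{BT,FS}, which were brought to Vlasov equations in \cite{CHR}. The treatment of fluctuations is inspired by Gordin's martingale method \cite{Gor} and Rostoker's dressed particles \cite{Ros}.

\subsection{Further questions}
Our results have three limitations. The kernel is smooth and $\kappa$ is small; a Penrose condition should be enough. Hyperbolicity is essential, so nothing is proved on the torus. Finally, we do not reach $t\sim N$ when $q\equiv1$. On that scale a positive fraction of the particles should enter any given neighbourhood of the null section, where the flow is no longer uniformly hyperbolic.

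\subsection{Organization of the article}
Section~\ref{sec:heur} explains the strategy. Section~\ref{sec:Y} constructs the vector fields along which we integrate by parts, and Section~\ref{sec:norms} turns them into estimates in anisotropic norms. Section~\ref{sec:landau} proves Landau damping for the empirical measure. Section~\ref{sec:LB} studies equation \eqref{eq:LB}, and Section~\ref{sec:fluct} computes the covariance of the fluctuations. The main results are proved in Section~\ref{sec:proofs}. Appendix~\ref{app} states the facts from microlocal analysis that we use.

\section{A heuristic scheme of proof}\label{sec:heur}

This section is not used in the proofs. Let $\nu_t$ be the empirical distribution of the speeds. Since $k$ has zero mean on each energy layer, $\frac{\dd}{\dd t}\la\nu_t,\psi\ra$ is a sum of products $\la\mu_t,a\ra\la\mu_t,b\ra$, where $a$ and $b$ have zero mean on each layer. Each factor should be of size $N^{-1/2}$, and \eqref{eq:LB} is a statement about their covariance. The difficulty is to compute it at time $N$, long after the particles have ceased to be independent.

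What survives is the smoothness of the law of $Z(t)$ along the unstable directions of the $N$-body flow. Along such a direction, one can move particle $i$ by a unit amount while every other particle moves by $\cO(1/N)$. Take a function of $z_i$ which oscillates in the unstable direction at frequency $R=N^\delta$. By integration by parts its expectation is $\cO(N^{-\infty})$, even after multiplication by a function of another particle of comparable frequency. At these frequencies, the particles therefore look independent at all times.

Now follow an observable backwards along the geodesic flow, and remove its frequencies above $R$ with a smoothing operator $S$. If $X$ is the geodesic vector field and $a_\tau=a\circ\varphi_\tau$, then
$$
\frac{\dd}{\dd s}\la\mu_s,Sa_{t-s}\ra=\la\mu_s,[X,S]a_{t-s}\ra+\la\mu_s,\{\Phi[\mu_s],Sa_{t-s}\}\ra .
$$
By mixing, $Sa_\tau$ decays exponentially, so the remote past is forgotten. The commutator oscillates at frequency $R$ in the unstable direction and plays the role of a noise. The last term leads to a Volterra equation. We use that equation first to bound the field, and then to absorb the last term into a dressed observable. After this, the product rule works like It\^o's formula and gives the covariance.

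\section{Unstable vector fields for the particle system}\label{sec:Y}

The main result of this section is Proposition~\ref{prop:Y}, which provides the integration by parts. It is the only place where we study the linearized $N$-body flow. Until \S\ref{ss:nocutoff}, the data $q$, $r_0$ and $u_0$ are as in Theorem~\ref{thm:main}.

\subsection{Geometrical setting and notations}
The speed of a particle is constant outside $\supp q$, so all speeds remain in $[r_0,r_0^{-1}]$. We embed this interval in a circle $\T$ and work on the closed manifold $M=\T\times M_1$, with the measure $\dd z=\dd r\,\dd\rL_1$. Let $X_1$ be the geodesic vector field of $M_1$. We extend $\{\mathrm H,\cdot\}$ to $M$ as $X=\mathsf v(r)X_1$, where $\mathsf v>0$ is smooth and $\mathsf v(r)=r$ on $[r_0,r_0^{-1}]$. Its flow is $\varphi_\tau$. The Hamiltonian vector fields of functions supported in $\{r\in\supp q\}$ are extended by zero. With $\Phi(t)=\Phi[\mu_t]$, the equations of motion read
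\begin{equation}\label{eq:motion}
\frac{\dd}{\dd t}b(z_j(t))=\big(Xb+\{\Phi(t),b\}\big)(z_j(t)),\qquad b\in\Cr^\infty(M).
\end{equation}

For a function $a$ on $M$ we write $a_\tau=a\circ\varphi_\tau$ and $\overline a(r)=\int a(r,\cdot)\dd\rL_1$. We call $a$ \emph{centered} if $\overline a=0$. Liverani's theorem on contact Anosov flows \cite{Liv} provides $\theta>0$ such that, for centered $a$,
\begin{equation}\label{eq:mix}
|\overline{a_\tau b}|\leqslant Ce^{-4\theta|\tau|}\|a\|_{\Cr^1}\|b\|_{\Cr^1}.
\end{equation}
We also have
\begin{equation}\label{eq:comm}
X_1(a_\tau)=(X_1a)_\tau,\qquad\partial_r(a_\tau)=(\partial_ra+\tau\mathsf v'X_1a)_\tau ,
\end{equation}
and therefore
\begin{equation}\label{eq:mix2}
|\partial_r^j\partial_\tau^\ell\,\overline{a_\tau b}|\leqslant C_{j,\ell}\,e^{-\theta|\tau|}\|a\|_{\Cr^{j+\ell+1}}\|b\|_{\Cr^{j+1}}.
\end{equation}

\begin{lemm}\label{lem:split}
There is $\lambda>0$ such that, for every $\eta>0$, one can find a smooth metric on $M$ and a smooth orthogonal splitting $TM=E_+\oplus E_-$ with the following properties.
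\begin{enumerate}
\item The metric is equivalent to a fixed one, uniformly in $\eta$. The bundle $E_+$ is contained in $TM_1$ and is $\eta$-close to the unstable bundle $E^u$.
\item Fix a metric connection preserving $E_\pm$, and write the linearization of $\varphi_s$ as $\nabla_sv=\cM^0v$. Then $\la\cM^0v,v\ra\geqslant3\lambda|v|^2$ on $E_+$ and $\la\cM^0v,v\ra\leqslant\lambda|v|^2$ on $E_-$. The off-diagonal blocks of $\cM^0$ have norm at most $\eta$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $E^{cs}$ be spanned by the stable bundle, $X_1$ and $\partial_r$. It is invariant, and $\dd\varphi_s$ grows at most linearly on it. For $\lambda$ small and $s_1$ large, the squared norms
$$
\int_0^{s_1}e^{8\lambda s}|\dd\varphi_{-s}v|^2\dd s\ \text{ on }E^u,\qquad\int_0^{s_1}e^{-\lambda s}|\dd\varphi_sv|^2\dd s\ \text{ on }E^{cs}
$$
grow along the flow at rates at least $8\lambda$ and at most $\lambda$, respectively. Declare the two bundles orthogonal. This metric and the projector onto $E^u$ are continuous and have continuous Lie derivatives along $X$, the latter being zero.

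Mollify both tensors in flow boxes which have $r$ as a coordinate. This approximates them uniformly, together with their Lie derivatives. The Riesz formula turns the second approximation into a projector $\pi_+$ with range $E_+\subset TM_1$ and kernel $E_-$. Replace the metric by the orthogonal sum of its restrictions to $E_\pm$. The lemma follows, since $2\la\cM^0v,v\ra$ is the Lie derivative of the metric and $[\pi_+,\cM^0]$ is that of $\pi_+$.
\end{proof}

\subsection{Statement}
No constant below depends on $N$, on $t$, or on $\kappa\in[-\kappa_0,\kappa_0]$. The symbol $\mathsf c_\ell(t)$ stands for a quantity $C_\ell+C'_\ell e^{-2\lambda t}$ in which $C_\ell$ does not depend on $u_0$. Given $i$, we set $w_i=1$ and $w_j=1/N$ for $j\neq i$.

\begin{prop}\label{prop:Y}
There is $C_*>0$ such that, for $\eta\leqslant\lambda/8$ and $\kappa_0=\kappa_0(\eta)$ small enough, the following holds. Let $U$ be a smooth section of $E_+$ with $|U|\leqslant1$, let $1\leqslant i\leqslant N$ and $t\geqslant0$. Regard all random variables as functions of $Z(t)\in M^N$. There are a smooth vector field $Y=Y^U_{i,t}$ and a smooth function $\mathfrak d$ on $M^N$ such that:
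\begin{enumerate}
\item the $i$-th component of $Y$ is within $C_*\eta$ of $U(z_i(t))$;
\item for $0\leqslant s\leqslant t$, $\ell\geqslant1$, $b\in\Cr^\infty(M)$ and all $j$,
$$\big|Y^\ell\big(b(z_j(s))\big)\big|\leqslant C_\ell\sum_{p=1}^\ell w_j^p\,\|b\|_{\Cr^p};$$
\item $\E[YG]=-\E[\mathfrak d\,G]$ for all smooth $G$, and $|Y^\ell\mathfrak d|\leqslant\mathsf c_\ell(t)$ for all $\ell\geqslant0$.
\end{enumerate}
\end{prop}

\subsection{A boundary value problem}
Fix a trajectory $Z(s)$, $0\leqslant s\leqslant t$. Along each $z_j(s)$ choose a parallel orthonormal frame adapted to $E_\pm$, and use it to define exponential coordinates $y_j\in\R^{2n}$ centered at $z_j(s)$. In these moving coordinates the particle system reads
$$
\dot y_j=\cV_j(s,y)=A_j(s,y_j)+\frac1N\sum_lW_{jl}(s,y_j,y_l).
$$
Uniformly in the trajectory, all $y$-derivatives of $A_j$ are $\cO(1)$, all those of $W_{jl}$ are $\cO(\kappa)$, and $D_yA_j(s,0)=\cM^0(z_j(s))+\cO(\kappa)$. Write $\cM(s)=D\cV(s,0)$, and let $\pi_\pm(y)$ be the projectors onto $E_\pm^N$.

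We use the norms $|v|_\infty=\max_j|v_j|$ and $|v|_w=\max_j|v_j|/w_j$, and write $|\cdot|_\bullet$ for either of them. For a matrix $Q$, let $\|Q\|_1$ be the sum of the absolute values of its entries. Since $\frac1N\sum_lw_l\leqslant2w_j$ for every $j$, we have for $p\geqslant1$
\begin{align}
|D^p\cV[v^1,\dots,v^p]|_\bullet&\leqslant C_p|v^1|_\bullet\,|v^2|_\infty\cdots|v^p|_\infty,\label{eq:DV}\\
\|D^{p+1}\cV[\,\cdot\,,v^1,\dots,v^p]\|_1&\leqslant C_p|v^1|_w\,|v^2|_\infty\cdots|v^p|_\infty.\label{eq:DV1}
\end{align}
For the same reason, $\cM=\cM_0+\cM_1$, where $\cM_0$ consists of the diagonal blocks of the matrices $\cM^0(z_j(s))$ and $\cM_1$ has norm at most $\eta+C|\kappa|$ for $|\cdot|_\bullet$. We choose $\kappa_0$ so that this is at most $2\eta$.

\begin{lemm}\label{lem:bvp}
Let $s_0\in[0,t]$ and $\|v\|=\sup_se^{2\lambda(s_0-s)}|v(s)|_\bullet$. For $b_\pm\in E_\pm^N$, the problem
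$$
\dot v=\cM v+F\ \ (s\neq s_0),\quad v(s_0^-)-v(s_0^+)=\xi,\quad\pi_-v(0^-)=b_-,\quad\pi_+v(t^+)=b_+
$$
has a unique solution, and
$$
\|v\|\leqslant4\big(\lambda^{-1}\|F\|+|\xi|_\bullet+e^{2\lambda s_0}|b_-|_\bullet+e^{2\lambda(s_0-t)}|b_+|_\bullet\big).
$$
If $F$, $\xi$ and $b_-$ vanish, then $|\pi_-v(t)|_\bullet\leqslant8\eta\lambda^{-1}|b_+|_\bullet$.
\end{lemm}

\begin{proof}
With $\cM_0$ in place of $\cM$, the particles decouple. Solve the $E_-$ components forwards from $0$ and the $E_+$ components backwards from $t$. After multiplication by $e^{2\lambda(s_0-s)}$, both evolutions contract at rate $\lambda$. This gives the bound with $2$ instead of $4$. Since $2\lambda^{-1}\cdot2\eta\leqslant1/2$, the term $\cM_1v$ is absorbed by a Neumann series. For the last claim, take $s_0=t$ and note that $\pi_-v$ solves the forward equation with zero data and source $\pi_-\cM_1v$.
\end{proof}

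\subsection{Proof of Proposition~\ref{prop:Y}}
\emph{The vector field.} Let $\mathbf U$ be the vector field on $M^N$ with $i$-th component $U(z_i)$ and all other components zero. Along each trajectory, let $v$ be the solution of the linearized equation with
\begin{equation}\label{eq:bc}
\pi_-v(0)=0,\qquad\pi_+v(t)=\mathbf U,
\end{equation}
and set $Y(Z(t))=v(t)$. By Lemma~\ref{lem:bvp} this defines a smooth vector field satisfying (i).

Let $y(\sigma,s)$ be the family of trajectories such that $y(0,\cdot)=0$ and $\sigma\mapsto y(\sigma,t)$ is an integral curve of $Y$. Then $Y^\ell$ acts as $\partial_\sigma^\ell$, and $v=\partial_\sigma y$ satisfies \eqref{eq:bc} for each $\sigma$. Differentiate the equation and the boundary conditions at $\sigma=0$. We find that $\partial_\sigma^\ell y$ solves the problem of Lemma~\ref{lem:bvp} with $s_0=t$ and $\xi=0$. Its source is a sum of terms $D^p\cV[\partial_\sigma^{\ell_1}y,\dots,\partial_\sigma^{\ell_p}y]$ with $p\geqslant2$. Its boundary data are products of lower order derivatives, taken particle by particle. By \eqref{eq:DV} and induction,
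\begin{equation}\label{eq:dy}
|\partial_\sigma^\ell y(0,s)|_w\leqslant C_\ell\,e^{-2\lambda(t-s)},\qquad\ell\geqslant1 .
\end{equation}
The chain rule gives (ii).

\emph{The divergence.} Let $Y_s$ be the transport of $Y$ to time $s$ by the $N$-body flow, so that $Y_s(Z(s))=v(s)$. The field $Y_0$ is a section of $E_+^N$, hence annihilates all the speeds. Apply the divergence theorem on $M_1^N$ at time $0$, with the speeds fixed. We get the identity in (iii) with
$$
\mathfrak d=\Tr P(0)+\sum_jv_j(0)\cdot\nabla(\log\mathsf J_j+\phi_0),\qquad P(s)=DY_s(y(s)),
$$
where $\mathsf J_j$ is the density of $\dd z$ in the coordinates $y_j$. By \eqref{eq:dy}, the sum and its $\sigma$-derivatives are $\cO(e^{-2\lambda t})$. It remains to bound $\Tr P(0)$, which does not involve $u_0$.

Let $\Gamma(s)$ be the projector whose range is the transport of $E_+^N$ from time $0$ and whose kernel is the transport of $E_-^N$ from time $t$. Thus $\Gamma(s_0)\xi=\widetilde v(s_0^-)$, where $\widetilde v$ solves the problem of Lemma~\ref{lem:bvp} with jump $\xi$ and no other data. Differentiate that problem in $\sigma$, and apply the lemma inductively in the norm $|\cdot|_\infty$, using \eqref{eq:DV} and \eqref{eq:dy}. This shows that $\partial_\sigma^\ell\Gamma(s)$ has norm at most $C_\ell$ for $|\cdot|_\infty$. In particular its entries are bounded.

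Along any nearby trajectory we have
$$
\dot\Gamma=[D\cV,\Gamma],\qquad\dot P=[D\cV,P]+Q,\qquad Q=D^2\cV[\,\cdot\,,v].
$$
Hence $\frac{\dd}{\dd s}\Tr(\Gamma P)=\Tr(\Gamma Q)$. Moreover $1-\Gamma(0)=(1-\Gamma(0))\pi_-$ and $\Gamma(t)=\Gamma(t)\pi_+$. Differentiating \eqref{eq:bc} in $y$ gives
$$
\pi_-P(0)=Q_0:=-(D\pi_-[\,\cdot\,])v(0),\qquad\pi_+P(t)=Q_1:=D\mathbf U-(D\pi_+[\,\cdot\,])v(t).
$$
Therefore
\begin{equation}\label{eq:trace}
\Tr P(0)=\Tr\big((1-\Gamma(0))Q_0\big)+\Tr\big(\Gamma(t)Q_1\big)-\int_0^t\Tr\big(\Gamma(s)Q(s)\big)\dd s .
\end{equation}
The matrices $Q_0$ and $Q_1$ are block diagonal, and by \eqref{eq:dy} the $\sigma$-derivatives of their $j$-th blocks are $\cO(w_j)$. By \eqref{eq:DV1} and \eqref{eq:dy}, $\|\partial_\sigma^\ell Q(s)\|_1\leqslant C_\ell e^{-2\lambda(t-s)}$. Since $\sum_jw_j\leqslant2$, all $\sigma$-derivatives of \eqref{eq:trace} are bounded uniformly in $N$ and $t$. This proves (iii). \qed

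\section{Anisotropic norms}\label{sec:norms}

We now introduce norms on test functions which are weak in the unstable direction and strong in the others. Proposition~\ref{prop:part} shows that the particles act boundedly on these norms, up to a sampling error. Proposition~\ref{prop:free} shows that the free flow makes them decay.

\subsection{Definitions}
Let $E'_+$ be the bundle given by Lemma~\ref{lem:split} for the reversed flow. Cover $M$ by finitely many charts $y:\Omega_\alpha\to(-1,1)^{2n}$. On each of them we take the frame of $TM$ formed by orthonormal frames of $E_+$ and $E'_+$, together with $X_1$ and $\partial_r$. We extend its members to global sections by cutoffs.

These frames are uniformly independent as $\eta\to0$. So there is $c_*>0$, independent of $\eta$, with the following property once the charts are small enough. For each $\alpha$ and each $\zeta\in\Z^{2n}\setminus\{0\}$, some member $V_\zeta$ of the frame satisfies
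\begin{equation}\label{eq:cone}
|V_\zeta(\zeta\cdot y)|\geqslant2c_*|\dd(\zeta\cdot y)|\quad\text{on }\Omega_\alpha .
\end{equation}
We now fix $\eta$ so small that, for the flow and for its reverse, the error in Proposition~\ref{prop:Y}(i) is at most $c_*$. This fixes the charts and a first value of $\kappa_0$.

Take $\rho_\alpha\in\Cr_c^\infty(\Omega_\alpha)$ with $\sum\rho_\alpha^2=1$. From now on $\zeta$ stands for a pair $(\alpha,\zeta)$. Fourier series give
$$
b=\sum_\zeta\widehat b(\zeta)e_\zeta,\qquad e_\zeta=\rho_\alpha e^{i\zeta\cdot y},\qquad\widehat b(\zeta)=(2\pi)^{-2n}\int b\,\rho_\alpha e^{-i\zeta\cdot y}\,\dd y .
$$
Let $\Lambda_u$ be the set of $\zeta\neq0$ for which $V_\zeta$ is a section of $E_+$, and let $\Lambda_{cs}$ be its complement. We define
$$
\|b\|_{[m]}=\sum_{\zeta\in\Lambda_{cs}}|\widehat b(\zeta)|+\sum_{\zeta\in\Lambda_u}|\zeta|^{-m}|\widehat b(\zeta)| .
$$
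We set $d=2n+2$. We denote by $\mathcal Y_{i,t}$ the finite family of the fields $Y^U_{i,t}$ with $U=V_\zeta$, $\zeta\in\Lambda_u$. An event holds \emph{with overwhelming probability} if its probability is $1-\cO(N^{-\infty})$.

\subsection{Estimates for the particles}

\begin{prop}\label{prop:part}
Let $m\geqslant1$.
\begin{enumerate}
\item Let $b\in\Cr^\infty(M)$ depend smoothly on $Z(t)$ as a parameter, and let $Y$ act on this parameter. Then
$$|\E\,b(z_i(t))|\leqslant\mathsf c_m(t)\sum_{Y\in\mathcal Y_{i,t}}\sum_{\ell\leqslant m}\E\|Y^\ell b\|_{[m]}.$$
\item With overwhelming probability, for all $t\leqslant N^2$ and all $b\in\Cr^\infty(M)$,
$$|\la\mu_t,b\ra|\leqslant\mathsf c_m(t)\|b\|_{[m]}+CN^{-1/2}(\log N)^2\|b\|_{\Cr^d}.$$
\item Every probability measure $\nu$ on $\T$ satisfies $|\la\nu,b\ra|\leqslant C_m\|b\|_{[m]}$.
\end{enumerate}
\end{prop}

\begin{proof}
Frequencies in $\Lambda_{cs}$ are handled by the bound $|e_\zeta|\leqslant1$. Let $\zeta\in\Lambda_u$, $Y=Y_{i,t}^{V_\zeta}$ and $\vartheta=\zeta\cdot y(z_i(t))$. On $\{z_i(t)\in\Omega_\alpha\}$ we have $|Y\vartheta|\geqslant c|\zeta|$ by \eqref{eq:cone}, and $|Y^\ell\vartheta|\leqslant C_\ell|\zeta|$. Let $Y^*=-Y-\mathfrak d$, which is the adjoint of $Y$ for $\E$, and let $\mathcal TG=Y^*(G/iY\vartheta)$. For $G$ supported in $\{z_i(t)\in\Omega_\alpha\}$ we have $Ge^{i\vartheta}=e^{i\vartheta}\mathcal TG-Y^*(Ge^{i\vartheta}/iY\vartheta)$. Iterating,
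\begin{equation}\label{eq:ibp}
Ge^{i\vartheta}=e^{i\vartheta}\mathcal T^mG-Y^*h,\qquad h=\sum_{\ell<m}\frac{e^{i\vartheta}\,\mathcal T^\ell G}{iY\vartheta},
\end{equation}
and $|\mathcal T^\ell G|\leqslant\mathsf c_\ell(t)|\zeta|^{-\ell}\sum_{p\leqslant\ell}|Y^pG|$. Since $\E[Y^*h]=0$, the choice $G=\widehat b(\zeta)\rho_\alpha(z_i(t))$ proves (i).

For (ii), take $i=1$ and $G=\rho_\alpha(z_1(t))$, so that $|h|\leqslant C/|\zeta|$. Let $\Xi$ be the real or the imaginary part of $\la\mu_t,e_\zeta\ra$. By Proposition~\ref{prop:Y}(ii), $|Y\Xi|\leqslant C|\zeta|/N$. Let $p$ be even. By exchangeability, one factor of $\Xi^p$ can be replaced by the real or imaginary part of $e_\zeta(z_1(t))$ inside the expectation. Then \eqref{eq:ibp} gives
$$
\E\,\Xi^p\leqslant\mathsf c_m(t)|\zeta|^{-m}\,\E|\Xi|^{p-1}+\frac{Cp}N\,\E\,\Xi^{p-2}.
$$
Hence $\|\Xi\|_{L^p}\leqslant\mathsf c_m(t)|\zeta|^{-m}+C\sqrt{p/N}$, with constants independent of $p$. Take $p\approx(\log N)^2$ and use $\mathbb P(|\Xi|>e\|\Xi\|_{L^p})\leqslant e^{-p}$. Then take a union bound over $|\zeta|\leqslant N$ and $t\in N^{-2}\Z\cap[0,N^2]$, noting that $|\partial_t\Xi|\leqslant C|\zeta|$. With overwhelming probability,
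$$
|\la\mu_t,e_\zeta\ra|\leqslant\mathsf c_m(t)|\zeta|^{-m}+N^{-1/2}(\log N)^2
$$
for all $t\leqslant N^2$ and all $\zeta\in\Lambda_u$ with $|\zeta|\leqslant N$. This gives (ii), because $\sum_{|\zeta|>N}|\widehat b(\zeta)|\leqslant CN^{-1}\|b\|_{\Cr^d}$.

For (iii), integrate by parts along $V_\zeta$ on each layer $\{r\}\times M_1$.
\end{proof}

\subsection{Estimates for the free flow}

\begin{prop}\label{prop:free}
Let $A\in\Psi^\ell(M)$, $\ell\in\R$, let $a$ be centered and $\tau\geqslant0$. Then
$$
|\widehat{Aa_\tau}(\zeta)|\leqslant C\la\zeta\ra^{\ell+1}e^{-\theta\tau}\|a\|_{\Cr^1}\qquad\text{for all }\zeta .
$$
Moreover there is $m=m(\ell)$ such that
$$
|\widehat{Aa_\tau}(\zeta)|\leqslant C\la\zeta\ra^{-d}e^{-\theta\tau}\|a\|_{\Cr^m}\qquad\text{for }\zeta\in\Lambda_{cs}.
$$
The constants are bounded by finitely many seminorms of $A$.
\end{prop}

\begin{proof}
By \eqref{eq:plane}, $\widehat{Aa_\tau}(\zeta)$ is the sum of two terms. The first is $I=\int a_\tau\,\mathsf w_\zeta e^{-i\zeta\cdot y}\dd z$, where $\mathsf w_\zeta$ is supported in the chart and $\|\mathsf w_\zeta\|_{\Cr^j}\leqslant C_j\la\zeta\ra^\ell$. The second is the integral of $a_\tau$ against a function which is $\cO(\la\zeta\ra^{-\infty})$ in $\Cr^1$; it is harmless by \eqref{eq:mix}. Again by \eqref{eq:mix},
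\begin{equation}\label{eq:I1}
|I|\leqslant C\la\zeta\ra^{\ell+1}e^{-4\theta\tau}\|a\|_{\Cr^1},
\end{equation}
which gives the first estimate. We claim that, for $\zeta\in\Lambda_{cs}\setminus\{0\}$ and every $j$,
\begin{equation}\label{eq:I2}
|I|\leqslant C_j\la\tau\ra^j\la\zeta\ra^{\ell-j}\|a\|_{\Cr^j}.
\end{equation}
If $V_\zeta$ is $X_1$ or $\partial_r$, integrate by parts along it and use \eqref{eq:comm}. If $V_\zeta$ is a section of $E'_+$, apply Proposition~\ref{prop:Y} to the reversed flow, with $N=1$, $\kappa=0$, $t=\tau$ and initial law proportional to $\dd z$. In this setting $a_\tau(z)$ is the value of $a$ at the initial point, so its $Y$-derivatives of order at most $j$ are bounded by $C_j\|a\|_{\Cr^j}$. Then \eqref{eq:ibp}, with phase $-\vartheta$ and $G=a_\tau\mathsf w_\zeta$, gives \eqref{eq:I2}. The second estimate follows from the geometric mean of \eqref{eq:I1} and \eqref{eq:I2}, with $j$ large.
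\end{proof}

For $R\geqslant1$, let $S=S_R$ be the smoothing operator of Appendix~\ref{app}. It preserves centered functions. Let $P$ be a differential operator of order at most one, and let $a$ be centered. Combining Proposition~\ref{prop:free} with \eqref{eq:S} and summing over $\zeta$, we get for $j,\ell\geqslant0$
\begin{align}
\|Sa_\tau\|_{\Cr^j}+\|[X,S]a_\tau\|_{\Cr^j}&\leqslant C_jR^{j+d}e^{-\theta\tau}\|a\|_{\Cr^1},\label{eq:S1}\\
\|PSa_\tau\|_{[d+1]}&\leqslant Ce^{-\theta\tau}\|P\|_{\Cr^{m_1}}\|a\|_{\Cr^{m_1}},\label{eq:S2}\\
\|[X,S]a_\tau\|_{[\ell+d+1]}+\|P(1-S)a_\tau\|_{[\ell+d+1]}&\leqslant C_{\ell,P}R^{-\ell}e^{-\theta\tau}\|a\|_{\Cr^{m(\ell)}}.\label{eq:S3}
\end{align}
Here $m_1\geqslant d$ is a fixed integer, $\|P\|_{\Cr^{m_1}}$ is the norm of the coefficients of $P$, and no constant depends on $R$.

\section{Landau damping for the empirical measure}\label{sec:landau}

We show that the particles damp their own field down to the level of sampling noise, and that it stays at this level well beyond the kinetic time.

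\begin{prop}\label{prop:landau}
There is $\kappa_0>0$, independent of $u_0$, such that the following holds. For $0<\eps<1/2$, set $\varpi(t)=e^{-\theta t/2}+N^{-1/2+\eps}$. There are $C$ and $m$ such that, with overwhelming probability,
\begin{equation}\label{eq:landau}
|\la\mu_t,a\ra|\leqslant C\varpi(t)\|a\|_{\Cr^m}\qquad\text{for all }t\leqslant N^2\text{ and all centered }a .
\end{equation}
If $u_0$ is homogeneous, one can take $\varpi(t)=N^{-1/2+\eps}$.
\end{prop}

\begin{proof}
Take $R=N^\delta$ with $\delta=\eps/(2d+2)$, and take $\ell\geqslant1/\delta$. We work on the event of Proposition~\ref{prop:part}(ii) for the two indices $d+1$ and $\ell+d+1$, with $N$ large. By \eqref{eq:motion},
$$
\la\mu_t,Sa\ra=\la\mu_0,Sa_t\ra+\int_0^t\Big(\la\mu_s,[X,S]a_{t-s}\ra+\la\mu_s,\{\Phi(s),Sa_{t-s}\}\ra\Big)\dd s .
$$
We have $|(1-S)a|\leqslant CN^{-1}\|a\|_{\Cr^m}$ for $m$ large. With $\tau=t-s$, the estimates \eqref{eq:S1}--\eqref{eq:S3} give
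\begin{align*}
|\la\mu_0,Sa_t\ra|&\leqslant Ce^{-\theta t}\|a\|_{\Cr^m},\\
|\la\mu_s,[X,S]a_\tau\ra|&\leqslant CN^{-1/2+\eps}e^{-\theta\tau}\|a\|_{\Cr^m},\\
|\la\mu_s,\{\Phi(s),Sa_\tau\}\ra|&\leqslant(C_1+Ce^{-2\lambda s})\,e^{-\theta\tau}\|\Phi(s)\|_{\Cr^{m_1+1}}\|a\|_{\Cr^{m_1}}.
\end{align*}
The constant $C_1$ depends neither on $\eps$ nor on $u_0$. Indeed, the last line uses only the index $d+1$, and $N^{-1/2}(\log N)^2R^{2d+1}\to0$. If $u_0$ is homogeneous, Hoeffding's inequality gives $|\la\mu_0-u_0,e_\zeta\ra|\leqslant N^{-1/2}(\log N)^2$ for all $|\zeta|\leqslant N$, with overwhelming probability. Since $Sa_t$ is centered, the first line is then $\cO(N^{-1/2+\eps})\|a\|_{\Cr^m}$.

Let $F(t)=\sup_{s\leqslant t}\|\Phi(s)\|_{\Cr^{m_1+1}}/\varpi(s)$. Since $\varpi(s)\leqslant e^{\theta(t-s)/2}\varpi(t)$, we obtain
\begin{equation}\label{eq:volt}
\frac{|\la\mu_t,a\ra|}{\varpi(t)}\leqslant C\|a\|_{\Cr^m}+\Big(\frac{2C_1}\theta F(t)+C\int_0^te^{-2\lambda s}F(s)\dd s\Big)\|a\|_{\Cr^{m_1}}.
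\end{equation}
Apply this to the $z$-derivatives of $k(z,\cdot)$, which are centered and have all their norms $\cO(\kappa)$. If $\kappa_0$ is small in terms of $C_1$, the term $F(t)$ is absorbed in the left-hand side. Gronwall's lemma then gives $F\leqslant C|\kappa|$, and \eqref{eq:volt} yields \eqref{eq:landau}.
\end{proof}

We record two consequences. Applying \eqref{eq:landau} to the derivatives of $k(z,\cdot)$ gives, for every $j$,
\begin{equation}\label{eq:field}
\|\Phi(t)\|_{\Cr^j}\leqslant C_j|\kappa|\varpi(t).
\end{equation}
Next, let $\nu_t$ be the empirical distribution of the speeds. For a function $\phi$ on $\Sigma$ set $\iota\phi=q(r)\phi(x)$; it is centered if $\phi$ has zero mean. Let $(\phi_j)_{j\geqslant1}$ be a real orthonormal basis of nonconstant Laplace eigenfunctions, so that $k(z,z')=\kappa\sum_j\iota\phi_j(z)\,\iota\rK\phi_j(z')$. For $\psi=\psi(r)$ write $\psi_E=\partial_E\psi$. Since $\{\Phi,\psi\}=-\psi_EX\Phi$,
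\begin{equation}\label{eq:current}
\frac{\dd}{\dd t}\la\nu_t,\psi\ra=-\sum_j\la\mu_t,\psi_EX\iota\phi_j\ra\,\la\mu_t,\kappa\,\iota\rK\phi_j\ra .
\end{equation}
Each $\Cr^m$ norm of $\phi_j$ grows polynomially in $j$, while those of $\rK\phi_j$ decay rapidly. All the test functions in \eqref{eq:current} are centered. So, on the event of Proposition~\ref{prop:landau},
\begin{equation}\label{eq:slow}
\Big|\frac{\dd}{\dd t}\la\nu_t,\psi\ra\Big|\leqslant C\varpi(t)^2\|\psi\|_{\Cr^{m+1}}.
\end{equation}

\section{The Lenard--Balescu equation}\label{sec:LB}

This section deals only with the limit equation. We describe its kernel, prove that it is well posed, and show that its solutions relax to equilibrium. Throughout, $\nu$ is a probability measure on $[r_0,r_0^{-1}]$ unless otherwise stated. We write $\|\cdot\|_{-\sigma}$ for the norm of $H^{-\sigma}(\T)$, where $\sigma\geqslant3$ is an integer.

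\subsection{The collision kernel}
We have $\la\mathsf C_r(\tau)\phi,\phi'\ra=\overline{(\iota\phi)_\tau\,\iota\phi'}(r)$ for real $\phi,\phi'$. By invariance of $\rL_1$ and time reversal, $\mathsf C_r(\tau)$ is real, symmetric and even in $\tau$. Hence $\Pi_r(\omega)$ is real, symmetric and even in $\omega$, and it is nonnegative by Bochner's theorem.

For any function $h(r)$ we have $\int h\{a,b\}\dd\rL=\int b\{h,a\}\dd\rL=\int(\partial_Eh)\,b\,Xa\,\dd\rL$. This shows that $\overline{\{a,b\}}=-\dive_E(\overline{b\,Xa})$. Define a distribution $\cR_\nu b$ on $\Sigma$ by
\begin{equation}\label{eq:R}
\la\cR_\nu b,\phi\ra=\la\nu,\{\iota\phi,b\}\ra=-\int\dive_E\big(\overline{b\,X\iota\phi}\big)\dd\nu .
\end{equation}
Then $\cR_\nu(\iota\phi)_\tau=\chi_\nu(\tau)\phi$. By \eqref{eq:mix2}, for centered $a$, for $\tau\geqslant0$ and for any distribution $\nu$ of order $\ell$,
\begin{equation}\label{eq:Rbound}
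|\la\cR_\nu a_\tau,\phi\ra|\leqslant C_\ell\,e^{-\theta\tau}\|\nu\|_{(\Cr^\ell)^*}\|a\|_{\Cr^{\ell+3}}\|\phi\|_{\Cr^{\ell+3}}.
\end{equation}
We decrease $\kappa_0$ one last time so that, for all probability measures $\nu$,
\begin{equation}\label{eq:small}
\int_0^\infty e^{\theta\tau/2}\|\kappa\rK\chi_\nu(\tau)\|_{\Cr^3\to\Cr^3}\,\dd\tau\leqslant\frac12 .
\end{equation}

\begin{lemm}\label{lem:B}
The kernel $B_\nu$ is symmetric, nonnegative and supported in $(\supp q)^2$. For all $j$ and $\sigma$, the map $\nu\mapsto B_\nu\in\Cr^j$ is bounded and Lipschitz for $\|\cdot\|_{-\sigma}$. If $\kappa K\neq0$, then $B_\nu(r,r_*)>0$ whenever $q(r)q(r_*)\neq0$.
\end{lemm}

\begin{proof}
By \eqref{eq:small}, the series $D_\nu=\sum_{p\geqslant0}(\kappa\rK\widehat\chi_\nu)^p\kappa\rK$ converges. Its sum is equal to its transpose. It has a smooth kernel, with zero mean in each variable, bounded in every $\Cr^j$ uniformly in $\omega$ and $\nu$. This kernel is Lipschitz in $\nu$, by \eqref{eq:Rbound} and the identity $D_\nu-D_{\nu'}=D_\nu(\widehat\chi_\nu-\widehat\chi_{\nu'})D_{\nu'}$. By \eqref{eq:mix2}, $\partial_r^j\Pi_r(\omega)=\cO(\la\omega\ra^{-\ell})$ as a bilinear form on $\Cr^{j+\ell+1}$. The regularity statements follow.

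The trace in \eqref{eq:B} is the value of the nonnegative form $\Pi_{r_*}\otimes\Pi_r$ on the kernel of $D_\nu$, so it is nonnegative. Taking transposes shows that it is symmetric in $(r,r_*)$.

For strict positivity it suffices, by continuity, to show that the trace is positive at $\omega=0$. We have $\Pi_r(0)=q(r)^2r^{-1}\Pi$ with $\Pi=\int_\R\mathsf M(t)\dd t$. The form $\Pi$ is definite on smooth functions of zero mean, by two known results. First, a smooth function of zero mean on $M_1$ whose time-integrated autocorrelation vanishes is a coboundary \cite[Theorem~1.1]{Gui}, so it integrates to zero on closed orbits. Second, on an Anosov manifold, a smooth function on $\Sigma$ which integrates to zero on all closed geodesics vanishes \cite{DS}.

Suppose that the trace vanishes, and let $D=D_\nu(0)$. The Cauchy--Schwarz inequality gives $\Pi D\Pi=0$. Since $D$ is smoothing and $\Pi$ is definite, $D\Pi=0$. By transposition $\Pi D=0$, so $D=0$ and $\kappa K=0$.
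\end{proof}

\subsection{Well-posedness and relaxation}
The weak form of \eqref{eq:LB} is
\begin{equation}\label{eq:weak}
\frac{\dd}{\dd\tau}\la f,\psi\ra=\la f,\cL_f\psi\ra,\qquad\cL_\nu\psi(r)=\int\Big(\dive_E(B_\nu\psi_E)-\psi_E\dive_{E_*}B_\nu\Big)\nu(\dd r_*).
\end{equation}
Thus $\cL_\nu=\mathsf a_\nu\partial_r^2+\mathsf b_\nu\partial_r$ with $\mathsf a_\nu\geqslant0$. The coefficients vanish where $q=0$, and they are bounded and Lipschitz in $\nu$ with values in every $\Cr^j$.

\begin{prop}\label{prop:wp}
For probability measures $\nu,\nu',\widetilde\nu,\widetilde\nu'$,
\begin{equation}\label{eq:stab}
\big(\cL_{\widetilde\nu}^*\nu-\cL_{\widetilde\nu'}^*\nu',\nu-\nu'\big)_{-\sigma}\leqslant C\|\nu-\nu'\|_{-\sigma}^2+C\|\widetilde\nu-\widetilde\nu'\|_{-\sigma}^2 .
\end{equation}
For every initial probability measure, \eqref{eq:weak} has a unique global solution. It depends continuously on the datum and conserves the energy.
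\end{prop}

\begin{proof}
Let $\psi=(1-\partial_r^2)^{-\sigma}(\nu-\nu')$, so that $\|\psi\|_{H^\sigma}=\|\nu-\nu'\|_{-\sigma}$. The left-hand side of \eqref{eq:stab} equals
$$(\cL_{\widetilde\nu}\psi,\psi)_{H^\sigma}+\la\nu',(\cL_{\widetilde\nu}-\cL_{\widetilde\nu'})\psi\ra .$$
Integration by parts gives $\int\psi^{(j)}(\cL_{\widetilde\nu}\psi)^{(j)}=-\int\mathsf a_{\widetilde\nu}|\psi^{(j+1)}|^2+\cO(\|\psi\|_{H^j}^2)$ for $j\leqslant\sigma$. So the first term is at most $C\|\psi\|_{H^\sigma}^2$. The second is at most $C\|\widetilde\nu-\widetilde\nu'\|_{-\sigma}\|\psi\|_{\Cr^2}$. This proves \eqref{eq:stab}, hence uniqueness and continuity.

Given a continuous curve $\widetilde\nu(\tau)$, the equation $\partial_\tau\nu=\cL_{\widetilde\nu}^*\nu$ is solved by the law of a diffusion. Its coefficients $\sqrt{2\mathsf a}$ and $\mathsf b$ are Lipschitz, because $\mathsf a$ is nonnegative and $\Cr^2$. The corresponding Picard iteration converges by \eqref{eq:stab}. Conservation of energy follows from the symmetry of $B$, on taking $\psi_E=1$.
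\end{proof}

\begin{prop}\label{prop:relax}
Assume that $\kappa K\neq0$, that $J=\{q\neq0\}$ is an interval, and that $f_0$ is a bounded density supported in $\overline J$. Then $f(\tau)$ converges weakly to the density $f_\infty$ of Corollary~\ref{cor:thermal}.
\end{prop}

\begin{proof}
Consider first a datum which is smooth and positive on $[r_0,r_0^{-1}]$. The solution solves a linear Fokker--Planck equation with smooth coefficients vanishing near the endpoints. It is therefore smooth, by the energy estimates above, and positive, by the maximum principle. The symmetry of $B$ gives the H-theorem
$$
\frac{\dd}{\dd\tau}\la f,\log f\ra=-\frac12\iint B_f\,(\partial_E\log f-\partial_{E_*}\log f_*)^2\,f(\dd r)f(\dd r_*)=:-\mathcal D(f).
$$
For $\Theta\in\Cr_c^\infty(J^2)$, set $I_\Theta(\nu)=\iint(\dive_E\Theta-\dive_{E_*}\Theta)\,\dd\nu\,\dd\nu$. By Lemma~\ref{lem:B} and compactness, $B_\nu$ has a positive lower bound on $\supp\Theta$, uniformly in $\nu$. Integration by parts and the Cauchy--Schwarz inequality give $I_\Theta(f)^2\leqslant C_\Theta\mathcal D(f)$. Hence
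$$
\sup_\tau\la f,\log f\ra\leqslant C,\qquad\int_0^\infty I_\Theta(f(\tau))^2\dd\tau\leqslant C'_\Theta ,
$$
with constants depending on the datum only through its supremum. By approximation, these bounds hold for the datum $f_0$ of the statement.

The function $I_\Theta(f(\tau))$ is Lipschitz, so it tends to zero. Let $h$ be a weak limit point of $f(\tau)$. It has finite entropy, so it is a density. It is supported in $\overline J$, since $\cL_\nu$ vanishes outside $J$. It satisfies $h_*\partial_Eh=h\,\partial_{E_*}h_*$ in $\mathcal D'(J^2)$. Testing in $r_*$ gives $\partial_Eh=-\beta h$ on $J$ for some $\beta\in\R$. The mean energy is a strictly decreasing function of $\beta$, so $h=f_\infty$.
\end{proof}

\section{The covariance of the fluctuations}\label{sec:fluct}

The aim of this section is to compute the expectation of \eqref{eq:current} at order $1/N$, at any time up to $N^2$. Lemma~\ref{lem:mart} represents a fluctuation as an approximate martingale. Proposition~\ref{prop:cov} gives the covariance, and Proposition~\ref{prop:ident} identifies the Lenard--Balescu operator.

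We fix a small $\eps>0$, take $m$ from Proposition~\ref{prop:landau}, and set
$$
R=N^{\eps/(m+d+2)},\qquad T=(\log N)^2,\qquad2T\leqslant t\leqslant N^2,\qquad\nu=\nu_{t-T}.
$$
The time $s$ ranges over $[t-T,t]$, and $\tau=t-s$. We write $\tO(N^{-p})$ for $\cO(N^{-p+C\eps})$ with an absolute constant $C$. Test functions are real. All bounds are linear in a sufficiently high $\Cr^j$ norm of each test function; for a bound $\cO(N^{-\infty})$, the order $j$ depends on the power of $N$. Pathwise bounds are stated on the event of Proposition~\ref{prop:landau}. Outside this event all quantities are polynomially bounded in $N$, so its complement contributes $\cO(N^{-\infty})$ to expectations.

Splitting $b=(b-\overline b)+\overline b$ and using \eqref{eq:landau}, \eqref{eq:field} and \eqref{eq:slow}, we have
\begin{equation}\label{eq:apriori}
\la\mu_s-\nu,b\ra=\tO(N^{-1/2})\|b\|_{\Cr^{m+1}},\qquad\|\Phi(s)\|_{\Cr^j}=\tO(N^{-1/2}).
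\end{equation}

\subsection{Dressed observables}
Let $a$ be centered. Let $c(\tau)=c^a(\tau)\in\Cr^\infty(\Sigma)$ solve
\begin{equation}\label{eq:c}
c(\tau)=\kappa\rK\cR_\nu a_\tau+\int_0^\tau\kappa\rK\chi_\nu(\tau-\tau')c(\tau')\,\dd\tau',
\end{equation}
and define
$$
\ba(\tau)=a_\tau+\int_0^\tau\big(\iota c(\tau')\big)_{\tau-\tau'}\,\dd\tau',\qquad g^a(\tau)=[X,S]\ba(\tau).
$$
By \eqref{eq:Rbound} and \eqref{eq:small}, $c$ exists, has zero mean, and is $\cO(e^{-\theta\tau/2})$ in every $\Cr^j$. Hence $\ba(\tau)$ is centered and satisfies \eqref{eq:S1} and \eqref{eq:S3} in place of $a_\tau$, with $\theta/2$ instead of $\theta$. Equation \eqref{eq:c} says that $c=\kappa\rK\cR_\nu\ba$. Therefore
\begin{equation}\label{eq:dual}
\partial_\tau\ba=X\ba+\iota c,\qquad\la\nu,\{\Phi(s),\ba(\tau)\}\ra=\la\mu_s,\iota c(\tau)\ra .
\end{equation}

The function $\ba$ is random, because $\nu$ is. Let $Y\in\mathcal Y_{i,s}$. Since $t-T\leqslant s$, Proposition~\ref{prop:Y}(ii) shows that $Y^\ell\nu$ is bounded in $(\Cr^\ell)^*$. Differentiating \eqref{eq:c} and using \eqref{eq:Rbound}, we see by induction that $Y^\ell c$ and $Y^\ell\ba$ obey the same estimates as $c$ and $\ba$.

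We call a random variable $G$ \emph{$(i,s)$-tame} if $|Y^\ell G|\leqslant C_\ell N^{p}$ for all $\ell\geqslant0$ and $Y\in\mathcal Y_{i,s}$, with $p$ independent of $\ell$. Products of tame variables are tame. By Proposition~\ref{prop:Y}(ii), the variables $\la\nu,\psi\ra$ and $\psi(r_j(s))$ are $(i,s)$-tame for all $i,j$ and any fixed smooth $\psi$. The key example is the following: if $j\neq i$, then $S\ba(\tau)(z_j(s))$ and $Sa_\tau(z_j(s))$ are $(i,s)$-tame. Indeed, each derivative falling on $z_j$ costs a factor $R$ by \eqref{eq:S1} and gains a factor $w_j=1/N$.

\begin{lemm}\label{lem:mart}
Let $A(s)=\la\mu_s,S\ba(t-s)\ra$. Then:
\begin{enumerate}
\item $A(s)=\tO(N^{-1/2})$, $A(t)=\la\mu_t,a\ra+\cO(N^{-\infty})$ and $A(t-T)=\cO(N^{-\infty})$;
\item $\dot A(s)=\la\mu_s,g^a(\tau)\ra+\tO(N^{-1})$;
\item $\E[G\,g^a(\tau)(z_i(s))]=\cO(N^{-\infty})$ for every $(i,s)$-tame $G$. The same holds with $[X,S]a_\tau$ in place of $g^a(\tau)$.
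\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{eq:S1}, $S\ba(\tau)$ and $g^a(\tau)$ are $\cO(N^\eps e^{-\theta\tau/2})$ in $\Cr^{m+2}$. Together with \eqref{eq:landau}, this gives (i). By \eqref{eq:motion} and \eqref{eq:dual},
$$
\dot A=\la\mu_s,g^a\ra+\la\mu_s-\nu,\{\Phi(s),S\ba\}\ra+\la\mu_s,(1-S)\iota c\ra-\la\nu,\{\Phi(s),(1-S)\ba\}\ra .
$$
The second term is $\tO(N^{-1})$ by \eqref{eq:apriori}. The third is $\cO(N^{-\infty})$ because $c$ is smooth. So is the fourth, by Proposition~\ref{prop:part}(iii) and \eqref{eq:S3}. This proves (ii).

For (iii), apply Proposition~\ref{prop:part}(i) to $b=G\,g^a(\tau)$ with the index $\ell+d+1$. By \eqref{eq:S3} and the Leibniz rule, the expectation is $\cO(N^pR^{-\ell})$, and $\ell$ is arbitrary.
\end{proof}

\subsection{The covariance}
For centered $a$ and $b$, with dressed observables $\ba$ and $\bb$, set
\begin{equation}\label{eq:Cov}
\mathcal C_\nu(a,b)=\la\nu,a^\sharp b^\sharp\ra,\qquad a^\sharp=a+\int_0^\infty\big(\iota c^a(\tau)\big)_{-\tau}\,\dd\tau .
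\end{equation}
Since $\varphi_\tau$ preserves $\nu$, we have $\mathcal C_\nu(a,b)=\lim_{\tau\to\infty}\la\nu,\ba(\tau)\bb(\tau)\ra$. By \eqref{eq:dual},
\begin{equation}\label{eq:Cov2}
\mathcal C_\nu(a,b)=\la\nu,ab\ra+\int_0^\infty\la\nu,\iota c^a\,\bb+\ba\,\iota c^b\ra\,\dd\tau .
\end{equation}

\begin{prop}\label{prop:cov}
Let $G=\la\nu,\psi_0\ra$ for a smooth function $\psi_0(r)$. Then
$$
\E\big[G\la\mu_t,a\ra\la\mu_t,b\ra\big]=\frac1N\,\E\big[G\,\mathcal C_\nu(a,b)\big]+\tO(N^{-3/2})\,\E|G|+\cO(N^{-\infty}).
$$
\end{prop}

\begin{proof}
Let $A$ and $A'$ be the processes of Lemma~\ref{lem:mart} for $a$ and $b$. By (i) and (ii) of that lemma,
$$
\frac{\dd}{\dd s}(AA')=\frac1{N^2}\sum_{i,j}\Big(g^a(z_i)\,S\bb(z_j)+g^b(z_i)\,S\ba(z_j)\Big)+\tO(N^{-3/2}),
$$
where $z_i=z_i(s)$. Multiply by $G$ and take the expectation. By Lemma~\ref{lem:mart}(iii), the terms with $i\neq j$ contribute $\cO(N^{-\infty})$. By \eqref{eq:apriori}, the terms with $i=j$ sum to
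$$
\frac1N\la\mu_s,g^aS\bb+g^bS\ba\ra=\frac1N\la\nu,g^aS\bb+g^bS\ba\ra+\tO(N^{-3/2}).
$$
We integrate over $s\in[t-T,t]$ and use Lemma~\ref{lem:mart}(i). It remains to show that
\begin{equation}\label{eq:qv}
\int_0^T\la\nu,g^aS\bb+g^bS\ba\ra\,\dd\tau=\mathcal C_\nu(a,b)+\cO(N^{-\infty}).
\end{equation}
By \eqref{eq:dual}, $g^a=(X-\partial_\tau)S\ba+S\iota c^a$. Since $X$ preserves $\nu$, the left-hand side of \eqref{eq:qv} equals
$$
\la\nu,Sa\,Sb\ra-\la\nu,S\ba(T)\,S\bb(T)\ra+\int_0^T\la\nu,(S\iota c^a)(S\bb)+(S\ba)(S\iota c^b)\ra\,\dd\tau .
$$
The second term is $\cO(N^{-\infty})$ by \eqref{eq:S1}. At the cost of $\cO(N^{-\infty})$, we can remove $S$ from the smooth functions $a$, $b$, $\iota c^a$ and $\iota c^b$. We can then remove it from $\ba$ and $\bb$, by Proposition~\ref{prop:part}(iii) and \eqref{eq:S3} with $P$ the multiplication by $\iota c^b$ or $\iota c^a$. Now \eqref{eq:qv} follows from \eqref{eq:Cov2}, whose integrand is $\cO(e^{-\theta\tau/2})$.
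\end{proof}

\subsection{Identification of the collision operator}

\begin{prop}\label{prop:ident}
For every probability measure $\nu$ and every smooth $\psi(r)$,
$$
-\sum_j\mathcal C_\nu\big(\psi_EX\iota\phi_j,\ \kappa\,\iota\rK\phi_j\big)=\la\nu,\cL_\nu\psi\ra .
$$
\end{prop}

\begin{proof}
We drop the index $\nu$, and a hat now denotes the Fourier transform in $\tau$ of a function or distribution supported in $[0,\infty)$. Set
$$
\Pi^1=\int\Pi_r\,\dd\nu,\qquad\Pi^\psi=\int\psi_E\Pi_r\,\dd\nu,\qquad\chi^\psi(\tau)=\int\dive_E\big(\psi_E\,\partial_\tau\mathsf C_r(\tau)\big)\dd\nu .
$$
Let $b=\kappa\,\iota\rK\phi_j$. Then $b^\sharp=\int(\iota\beta(\tau))_{-\tau}\dd\tau$ with $\beta=\kappa\rK\phi_j\,\delta_0+c^b$. Equation \eqref{eq:c} reads $\widehat\beta=\kappa\rK\phi_j+\kappa\rK\widehat\chi\,\widehat\beta$, so $\widehat\beta=D\phi_j$.

Let $a=\psi_EX\iota\phi_j=\psi_E\int(\iota\phi_j)_{-\tau}\,\delta_0'(\tau)\dd\tau$. By \eqref{eq:R}, $\cR a_\tau=\partial_\tau\chi^\psi(\tau)\phi_j$. Since $\mathsf C_r$ is even, $\chi^\psi(0)=0$, and \eqref{eq:c} gives $\widehat{c^a}=i\omega D\widehat\chi^\psi\phi_j$.

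We insert these expressions in \eqref{eq:Cov} and use
$$
\overline{(\iota\phi)_{-\tau}(\iota\phi')_{-\tau'}}(r)=\frac1{2\pi}\int e^{-i\omega(\tau-\tau')}\la\Pi_r(\omega)\phi,\phi'\ra\,\dd\omega .
$$
All sums and integrals converge absolutely, as in Lemma~\ref{lem:B}. The quantity $\mathcal J$ that we want to compute is therefore
$$
\mathcal J=-\frac1{2\pi}\int i\omega\,\Tr\big[D^*\Pi^\psi+D^*\Pi^1D\,\widehat\chi^\psi\big]\,\dd\omega .
$$
It is real, and $\Pi^\psi$ and $D^*\Pi^1D$ are Hermitian. With $\Ima A=(A-A^*)/2i$, we get
$$
\mathcal J=\frac1{2\pi}\int\omega\,\Tr\big[-(\Ima D)\,\Pi^\psi+D^*\Pi^1D\,\Ima\widehat\chi^\psi\big]\,\dd\omega .
$$
The identities $D=\kappa\rK+\kappa\rK\widehat\chi D$ and $D^*=\kappa\rK+D^*\widehat\chi^*\kappa\rK$ imply $\Ima D=D^*(\Ima\widehat\chi)D$. Moreover $-\int_0^\infty\sin(\omega\tau)\,\partial_\tau\mathsf C_r\,\dd\tau=\frac\omega2\Pi_r(\omega)$, so
$$
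\Ima\widehat\chi=\frac\omega2\int\dive_{E_*}\Pi_{r_*}\,\nu(\dd r_*),\qquad\Ima\widehat\chi^\psi=\frac\omega2\int\dive_E(\psi_E\Pi_r)\,\nu(\dd r).
$$
Comparing with \eqref{eq:B}, we find $\mathcal J=\iint\big(\dive_E(B\psi_E)-\psi_E\dive_{E_*}B\big)\dd\nu\,\dd\nu$.
\end{proof}

Together, \eqref{eq:current} and the last two propositions give, for $G$ as in Proposition~\ref{prop:cov},
\begin{equation}\label{eq:drift}
\E\Big[G\,\frac{\dd}{\dd t}\la\nu_t,\psi\ra\Big]=\frac1N\,\E\big[G\,\la\nu_{t-T},\cL_{\nu_{t-T}}\psi\ra\big]+\tO(N^{-3/2})\,\E|G|+\cO(N^{-\infty}).
\end{equation}

\section{Proof of the main results}\label{sec:proofs}

We first combine \eqref{eq:drift} with the stability estimate \eqref{eq:stab} to prove Theorem~\ref{thm:main}. We then follow a single particle in order to remove the cutoff. The conventions of Section~\ref{sec:fluct} remain in force.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:thermal}}
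\emph{The Vlasov stage.} The force is smooth on the compact manifold $M$. Dobrushin's estimate \cite{Dob} gives $W_1(\mu_t,u(t))\leqslant Ce^{Ct}W_1(\mu_0,u_0)$ for the Wasserstein distance, and $\E W_1(\mu_0,u_0)\leqslant CN^{-1/2n}$ in dimension $2n\geqslant4$ \cite{FG}. So there is $\delta_0>0$ such that
\begin{equation}\label{eq:dob}
\E W_1(\mu_t,u(t))\leqslant CN^{-1/4n}\qquad\text{for }t\leqslant t_0:=\delta_0\log N .
\end{equation}
Let $N\to\infty$ at fixed time in \eqref{eq:landau} and in the integrated form of \eqref{eq:slow}. We obtain a probability measure $f_0$ on the speeds such that
\begin{equation}\label{eq:vlasovlimit}
|\la u(t)-f_0,\psi\ra|\leqslant Ce^{-\theta t/2}\|\psi\|_{\Cr^{m+1}}.
\end{equation}
It has a bounded density, since $u$ is transported by a Hamiltonian flow. Let $f$ be the solution given by Proposition~\ref{prop:wp}, and set $\varrho(t)=\nu_t-f(t/N)$. We take $\sigma$ large enough, depending on $\eps$.

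For $t_0\leqslant t\leqslant2T$, the estimates \eqref{eq:slow}, \eqref{eq:dob} and \eqref{eq:vlasovlimit} give
\begin{equation}\label{eq:init}
\E\|\varrho(t)\|_{-\sigma}^2\leqslant CN^{-2\gamma}
\end{equation}
for some $\gamma\in(0,1/4n)$. If $u_0$ is homogeneous, then $\E\|\varrho(0)\|_{-\sigma}^2\leqslant C/N$, and $\varrho$ varies by $\tO(N^{-1})$ on $[0,2T]$. In that case the bound $\tO(N^{-1})$ holds in \eqref{eq:init} on all of $[0,2T]$.

\emph{The kinetic stage.} Let $2T\leqslant t\leqslant N^2$. Write $\|\varrho\|_{-\sigma}^2=\sum_jp_j^{-\sigma}\la\varrho,\psi_j\ra^2$, where $(\psi_j)$ is a real orthonormal eigenbasis of $1-\partial_r^2$ with eigenvalues $p_j$. By \eqref{eq:slow}, $\frac{\dd}{\dd t}\la\varrho,\psi_j\ra=\tO(N^{-1})$. In the derivative of $\la\varrho,\psi_j\ra^2$ we may therefore replace the undifferentiated factor by $G_j=\la\varrho(t-T),\psi_j\ra$, at the cost of $\tO(N^{-2})$. This variable has the form required in \eqref{eq:drift}, since $f$ is deterministic.

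We apply \eqref{eq:drift} with $G=G_j$ and $\psi=\psi_j$. Then we replace $t-T$ by $t$ again, at the same cost. The errors grow polynomially in $j$, so they are summable for $\sigma$ large. We obtain
$$
\frac{\dd}{\dd t}\E\|\varrho\|_{-\sigma}^2=\frac2N\,\E\big(\cL_{\nu_t}^*\nu_t-\cL_f^*f,\varrho\big)_{-\sigma}+\tO(N^{-3/2})\,\E\|\varrho\|_{-\sigma}+\tO(N^{-2}),
$$
with $f=f(t/N)$. By \eqref{eq:stab} and Young's inequality, this is at most $CN^{-1}\E\|\varrho\|_{-\sigma}^2+\tO(N^{-2})$. Gronwall's lemma yields
\begin{equation}\label{eq:gronwall}
\E\|\varrho(t)\|_{-\sigma}^2\leqslant Ce^{Ct/N}\big(\E\|\varrho(2T)\|_{-\sigma}^2+\tO(N^{-1})\big).
\end{equation}

\emph{Conclusion.} For $t\leqslant t_0$, \eqref{eq:main} follows from \eqref{eq:dob}, since $\la f(t/N)-f_0,\psi\ra=\cO(t/N)$. For $t_0\leqslant t\leqslant N^2$, we write the quantity to be estimated as
$$
\la\mu_t,\psi-\overline\psi\ra+\la\varrho(t),\overline\psi\ra-\la u(t)-f_0,\psi\ra
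$$
and use \eqref{eq:landau}, \eqref{eq:init}, \eqref{eq:gronwall} and \eqref{eq:vlasovlimit}, decreasing $\gamma$ if necessary. In the homogeneous case the last term vanishes, and this decomposition gives the rate $N^{-1/2+C\eps}$ on all of $[0,N^2]$. For $t>N^2$, \eqref{eq:main} is trivial. This proves Theorem~\ref{thm:main}.

Under the assumptions of Corollary~\ref{cor:thermal}, the region $\{r\in\overline J\}$ is invariant, so $f_0$ is supported in $\overline J$. The corollary follows from \eqref{eq:main} with $c<\gamma/C$, from \eqref{eq:vlasovlimit} and from Proposition~\ref{prop:relax}. \qed

\subsection{A tagged particle}

\begin{lemm}\label{lem:tag}
For a fixed smooth $\psi(r)$ and $2T\leqslant t\leqslant N^2$,
$$
\Big|\frac{\dd}{\dd t}\E\,\psi(r_1(t))\Big|\leqslant\tO(N^{-1})\sup_{t-T\leqslant s\leqslant t}\mathbb P\big(r_1(s)\in\supp\psi\big)+\cO(N^{-\infty}).
$$
\end{lemm}

\begin{proof}
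As in \eqref{eq:current}, $\frac{\dd}{\dd t}\psi(r_1)$ is a rapidly convergent sum of terms $-\psi_E(r_1)\,b(z_1)\la\mu_t,a\ra$ with $a$ and $b$ centered. Let $A$ be as in Lemma~\ref{lem:mart}, let $F(s)=\psi_E(r_1(s))\,Sb_{t-s}(z_1(s))$, and let $\mathbf 1_s$ be the indicator function of $\{r_1(s)\in\supp\psi\}$. Up to $\cO(N^{-\infty})$, the product $FA$ vanishes at $s=t-T$ and equals $\psi_E(r_1)\,b(z_1)\la\mu_t,a\ra$ at $s=t$. By \eqref{eq:motion} and \eqref{eq:apriori},
$$\dot F=\psi_E(r_1)\,[X,S]b_\tau(z_1)+\tO(N^{-1/2})\mathbf 1_s .$$
Hence, by Lemma~\ref{lem:mart},
$$
\frac{\dd}{\dd s}(FA)=\frac{\psi_E(r_1)}N\sum_j\Big([X,S]b_\tau(z_1)\,S\ba(z_j)+Sb_\tau(z_1)\,g^a(z_j)\Big)+\tO(N^{-1})\mathbf 1_s .
$$
The term $j=1$ is $\tO(N^{-1})\mathbf 1_s$. For $j\neq1$, both products have expectation $\cO(N^{-\infty})$ by Lemma~\ref{lem:mart}(iii), applied with $i=1$ to the first and with $i=j$ to the second. We conclude by integrating in $s$.
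\end{proof}

\subsection{Proof of Theorem~\ref{thm:newton}}\label{ss:nocutoff}
Let $u_0$ be supported in $\{r_-\leqslant r\leqslant r_+\}$, with $r_->0$. Choose a cutoff $q$ equal to $1$ on $[r_-/4,4r_+]$, and consider first the system with this cutoff.

By \eqref{eq:field}, $|\dot r_i|\leqslant C|\kappa|\varpi(t)$ with overwhelming probability. Decrease $\kappa_0$, in terms of $u_0$ and of the constant for $\eps=1/4$. Then all speeds stay in $[r_-/2,2r_+]$ up to time $2T$, with overwhelming probability. By \eqref{eq:vlasovlimit}, the same holds at all times for the characteristics of \eqref{eq:vlasov} issued from $\supp u_0$. So $u$ also solves the Vlasov equation with $q\equiv1$.

Fix an integer $p$. Choose smooth functions $0\leqslant\psi_0,\dots,\psi_p\leqslant1$ which vanish on $[r_-/2,2r_+]$, equal $1$ outside $[r_-/3,3r_+]$, and satisfy $\psi_{l-1}=1$ on $\supp\psi_l$. Let
$$\mathsf m_l=\sup_{t\leqslant N^{1-\eps_0}}\E\,\psi_l(r_1(t)).$$
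We integrate Lemma~\ref{lem:tag} from time $2T$, with $\eps$ small compared with $\eps_0$. This gives
$$\mathsf m_l\leqslant CN^{-\eps_0/2}\,\mathsf m_{l-1}+\cO(N^{-\infty}),$$
so $\mathsf m_p=\cO(N^{-p\eps_0/2})$. The integer $p$ is arbitrary and the speeds are uniformly Lipschitz in time. We take a union bound over the particles and over the times in $N^{-1}\Z$. With overwhelming probability, all speeds stay in $(r_-/4,4r_+)$ up to time $N^{1-\eps_0}$.

On this event the trajectory coincides with that of the system without cutoff. It therefore suffices to prove (i) and (ii) with the cutoff. Statement (i) follows from \eqref{eq:main}, because $\la f(t/N)-f_0,\psi\ra=\cO(t/N)\|\psi\|_{\Cr^m}$.

For (ii), we have $\E\la\nu_0,\psi\ra=\la u_0,\psi\ra$. By \eqref{eq:slow}, the interval $[0,2T]$ contributes $\tO(N^{-1})$, which is $o(t_N/N)$ for $\eps$ small. On $[2T,t_N]$ we use \eqref{eq:drift} with $G=1$. By \eqref{eq:main} and Lemma~\ref{lem:B}, $\E\la\nu_{t-T},\cL_{\nu_{t-T}}\psi\ra$ converges to $\la u_0,\cL_{u_0}\psi\ra=\la\mathcal Q(u_0),\psi\ra$, uniformly for $t\leqslant N^{1-\eps_0}$. This limit involves $q$ only near the support of $u_0$, where $q=1$. \qed

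\appendix
\section{Toolbox on microlocal analysis}\label{app}

We denote by $\Psi^\ell(M)$ the pseudodifferential operators with symbols in $S^\ell_{1,0}$. They are stable under composition and transposition, and $[X,\Psi^\ell]\subset\Psi^\ell$, with continuity for the natural seminorms \cite[\S18.1]{Hor}. We use two further facts.

First, let $A\in\Psi^\ell$ and let $\rho$ be a cutoff supported in a chart $y$. By the definition of the local symbol and by pseudolocality \cite[\S18.1]{Hor},
\begin{equation}\label{eq:plane}
A(\rho\,e^{-i\zeta\cdot y})=\mathsf w_\zeta\,e^{-i\zeta\cdot y}+\cO_{\Cr^j}(\la\zeta\ra^{-\infty}),\qquad\|\mathsf w_\zeta\|_{\Cr^j}\leqslant C_j\la\zeta\ra^\ell ,
\end{equation}
for every $j$, where $\mathsf w_\zeta$ is supported in a fixed compact subset of the chart. Each constant is bounded by finitely many seminorms of $A$. In Proposition~\ref{prop:free} this is applied to the transpose of $A$ for the measure $\dd z$.

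Second, let $\Delta=\partial_r^2+\Delta_{M_1}$, where $\Delta_{M_1}$ is the Laplacian of the Sasaki metric, whose volume is proportional to $\rL_1$. The map $p\mapsto p(\sqrt{-\Delta})$ is continuous from even symbols of order $\ell$ on $\R$ to $\Psi^\ell(M)$ \cite[Chapter~XII, \S1]{Tay}. Fix a real even function $p_0\in\Cr_c^\infty(\R)$ equal to $1$ near $0$, and set $S_R=p_0(\sqrt{-\Delta}/R)$. This operator commutes with $b\mapsto\overline b$. For every $\ell\geqslant0$, uniformly in $R\geqslant1$,
\begin{equation}\label{eq:S}
\begin{aligned}
&R^{-\ell}S_R\ \text{ and }\ R^{-\ell}[X,S_R]&&\text{are bounded in }\Psi^{-\ell},\\
&R^{\ell}(1-S_R)\ \text{ and }\ R^{\ell}[X,S_R]&&\text{are bounded in }\Psi^{\ell}.
\end{aligned}
\end{equation}

\end{document}
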